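\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\prty}{par}
\newcommand{\Fam}{\mathcal{H}}
\newcommand{\Bot}{\mathcal{B}}
\newcommand{\Tight}{\mathcal{T}}

\title{\textbf{Resolution Proofs May Be Longer\\ Than Any Bottleneck Can Show}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that for some constant $k$ there are unsatisfiable $k$-CNF
  formulas over $n$ variables that require size $1.53^n$ in general
  resolution. The strongest previous bound, due to Beck and
  Impagliazzo (2013), approaches $(3/2)^n$. We also prove that $3/2$
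  is the exact limit of bottleneck counting, the method behind the
  usual random restriction and adversary arguments: it cannot give
  more than $(3/2)^n n^{O(k)}$ for any $k$-CNF formula. Our lower
  bound passes this limit by combining the order in which clauses are
  derived with the Sauer--Shelah lemma. We do not reach the bound
  $2^{(1-\varepsilon)n}$, and the Strong Exponential Time Hypothesis
  for general resolution remains open.
\end{abstract}

\section{Introduction}

Proof complexity asks how long a certificate of unsatisfiability must
be when it is written in a given formal system. For resolution this is
also a question about algorithms. The run of a conflict-driven clause
learning (CDCL) solver on an unsatisfiable formula can be turned into
a resolution refutation with polynomial overhead~\cite{BKS04}, so a
lower bound on refutation size applies to all such solvers at once.

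The basic upper bounds come from exhaustive search. Every
unsatisfiable formula over $n$ variables has a refutation of size
$O(2^n)$, and one that is refutable in width $w$ has a refutation of
size $n^{O(w)}$. Atserias, Lauria, and Nordstr\"om~\cite{ALN16} proved
that the second bound is tight up to a constant factor in the
exponent, and asked whether this factor can be removed. We study the
same question at the other end of the scale, where $w$ is close to~$n$.
Here the constant in the exponent decides whether resolution can
always do exponentially better than trying all assignments.

\subsection{Background}

Following Haken's lower bound for the pigeonhole
principle~\cite{Hak85}, bounds of the form $2^{\Omega(n)}$ were proved
for formulas of constant width in~\cite{Urq87,CS88}. The constants in
these exponents are small. One says that the \emph{Strong Exponential
Time Hypothesis (SETH)} holds for a proof system if for every
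$\varepsilon>0$ there is a $k$ such that some $k$-CNF formulas require
refutations of size $2^{(1-\varepsilon)n}$. The name comes from the
corresponding hypothesis about algorithms~\cite{IP01}. That hypothesis
has recently been refuted by algebraic methods (see~\cite{Gas26} for
an account), but this does not affect the question for resolution.

SETH is known to hold for several restricted forms of resolution.
Pudl\'ak and Impagliazzo~\cite{PI00} proved it for tree-like
resolution, and Beck and Impagliazzo~\cite{BI13} for regular
resolution, where no variable is resolved twice along a path. Bonacina
and Talebanfard~\cite{BT17} allowed a small fraction of the variables
to be resolved repeatedly. Efremenko and Itsykson~\cite{EI25} allowed
all refutations of depth $n$, even in resolution over parities.

Much less is known without such restrictions. Beck and
Impagliazzo~\cite{BI13} constructed $k$-CNF formulas that require
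width $(1-\varepsilon)n$ and size $(3/2)^{(1-\varepsilon)n}$ in
general resolution. The dependence of $\varepsilon$ on $k$ in the
width bound was improved in~\cite{BT16}. As far as we know, the base
$3/2$ has not been improved.

Most size lower bounds for resolution follow one pattern. Call a set
of clauses a \emph{bottleneck} for $F$ if every refutation of $F$
contains one of them. One exhibits a random bottleneck that contains
any fixed clause with probability at most $\lambda$, and concludes by
a union bound that every refutation has at least $1/\lambda$ clauses.
In Haken's argument the bottleneck is determined by a truth
assignment. In random restriction arguments, such as those
in~\cite{BP96,ALN16}, it consists of the clauses that remain wide
after the restriction. In games~\cite{Pud00} it consists of positions
that a strategy of the adversary forces the prover to visit. We write
$S^*(F)$ for the supremum of the bounds $1/\lambda$ that can be proved
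in this way, and call it the \emph{fractional size} of~$F$.

A second group of methods goes through monotone circuits and two-party
communication~\cite{HC99,GGKS20}. These cannot help here, because the
protocol in which one player announces half of the variables already
has size $2^{n/2}n^{O(k)}$.

\subsection{Our results}

Our main result is a lower bound for general resolution with a base
larger than~$3/2$.

\begin{theorem}\label{th:main}
  For every $c<112/73=1.534\ldots$ there is a $k$ such that, for
  infinitely many~$n$, some unsatisfiable $k$-CNF formula over $n$
  variables requires resolution refutations of size at least~$c^n$.
\end{theorem}

The numerical gain is modest. Our second result shows that no gain in
the base at all can come from bottleneck counting, however the
formulas and the bottlenecks are chosen.

\begin{theorem}\label{th:barrier}
  Every unsatisfiable $k$-CNF formula $F$ over $n$ variables satisfies
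  \[
    S^*(F)\le 3\,(2n+1)^k\,(3/2)^n .
  \]
  On the other hand, for every $c<3/2$ there is a $k$ such that, for
  infinitely many~$n$, some unsatisfiable $k$-CNF formula $F$ over $n$
  variables satisfies $S^*(F)\ge c^n$.
\end{theorem}

Thus the bound of Beck and Impagliazzo is the best that this method
can give, and the formulas in Theorem~\ref{th:main} have size
exponentially larger than their fractional size.

Theorem~\ref{th:main} places no condition on the depth, space, or
regularity of the refutation. By the translation in~\cite{BKS04} it
has the following consequence for solvers whose reasoning stays within
resolution.

\begin{corollary}
  There are a constant $k$ and an infinite family of $k$-CNF formulas
  on which every resolution-based CDCL solver takes time at least
  $1.53^n$, whatever its decision heuristic, restart policy, and
  clause deletion policy.
\end{corollary}

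The base $3/2$ also appears in circuit complexity. Basu et
al.~\cite{BBGL08} proved that a threshold of conjunctions computing
parity needs $(3/2)^n$ conjunctions, and this implies the same bound
for decision lists of conjunctions. Our proof improves the bound for
decision lists.

\begin{theorem}\label{th:dl}
  Every decision list of conjunctions that computes the parity of $n$
  bits has length at least $(112/73)^n/(8n+8)$.
\end{theorem}

We stress that we do not prove SETH for general resolution. Our
formulas cannot do so, since they have refutations of size
$O(1.71^n)$.

\subsection{Discussion of proof techniques}

We take a formula that requires nearly maximal width and replace each
variable by the exclusive or of a block of new variables. The same
formulas are used in~\cite{BT17}. Apply a random restriction $\rho$ to
a refutation. A standard width argument finds a clause $C$ such that
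$\rho$ and the assignment falsifying $C$ are consistent and together
set almost all variables. Call the variables that do not occur in $C$
its \emph{holes}. If $\rho$ chooses each of $0$, $1$, and ``unset''
with probability $1/3$, then each variable is handled correctly with
probability $2/3$, whether it is a hole or not. This gives the bound
$(3/2)^n$.

This calculation gives a clause with $d$ holes credit for all $2^d$
ways in which $\rho$ can fill them. We give credit for $\rho$ only to
the \emph{first} clause of the refutation that survives~$\rho$, in a
suitable sense. Fix $\rho$ outside a set $\Delta$ of holes of $C$, and
consider the fillings of $\Delta$ for which $C$ comes first. There are
two cases.
\begin{enumerate}
\item There are few such fillings. Then $C$ receives less credit than
  the union bound gave it.
\item There are many. Then they shatter a large set $H\subseteq\Delta$.
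  Suppose that an earlier clause is compatible with $\rho$ outside
  $\Delta$ and has holes on all of $\Delta\setminus H$. Whatever it
  says about $H$, one of the fillings agrees with it, and for this
  filling $C$ would not come first. So there is no such clause, and
  $C$ can be recovered without knowing where $H$ is. Descriptions that
  omit $H$ are scarce, so the second case accounts for few
  restrictions, \emph{no matter how long the refutation is}.
\end{enumerate}
One application of the Cauchy--Schwarz inequality balances the two
cases. The bound in the second case depends on how the clauses of the
refutation exclude each other, which is why
Theorem~\ref{th:barrier} does not apply to it.

Several ingredients are borrowed. The width argument uses the
characterization of Atserias and Dalmau~\cite{AD08}. Recovering an
object from a short description is in the spirit of Razborov's proof
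of the switching lemma~\cite{Raz95}. Keeping track of which terms of
an ordered list come first under a random restriction is central to
the work on decision lists in~\cite{LWZ20,Ros21}. We have not seen
shattering used in this way before.

\subsection{Outline of this paper}

Section~\ref{sec:prelim} contains the preliminaries. In
Section~\ref{sec:warmup} we find the clause to which a restriction is
credited, and rederive the bound $(3/2)^n$ as a warm-up.
Section~\ref{sec:main} proves Theorems~\ref{th:main} and~\ref{th:dl}.
Section~\ref{sec:barrier} proves the limit on bottleneck counting, and
Section~\ref{sec:upper} gives the upper bound for our formulas.
Section~\ref{sec:conclusion} lists some open problems.

\section{Preliminaries}\label{sec:prelim}

A \emph{clause} is a disjunction of literals over distinct variables,
viewed as a set. Its \emph{width} is its number of literals. A
\emph{$k$-CNF formula} is a set of clauses of width at most~$k$,
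called its \emph{axioms}. A \emph{resolution derivation} is a sequence
of clauses, each of which is an axiom, a \emph{weakening} (superset)
of an earlier clause, or the \emph{resolvent} $A\lor B$ of two earlier
clauses $A\lor x$ and $B\lor\overline{x}$. A \emph{refutation} is a
derivation of the empty clause. The \emph{size} of a derivation is its
number of clauses, and its \emph{width} is the largest width of any of
them.

We use the terms \emph{partial assignment} and \emph{restriction}
interchangeably. We write $\dom(\alpha)$ for the set of variables that
$\alpha$ sets, and $|\alpha|$ for their number. Two partial
assignments are \emph{consistent} if they agree wherever both are
defined, and then their union is a partial assignment. For a clause
$C$, let $\alpha_C$ be the smallest partial assignment that
falsifies~$C$. For a partial assignment $\alpha$, let $C_\alpha$ be
the clause with $\alpha_{C_\alpha}=\alpha$.

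Suppose that the variables are partitioned into \emph{blocks}
$V_1,\dots,V_m$. A partial assignment $\gamma$ \emph{completes} the
block $V_i$ if $V_i\subseteq\dom(\gamma)$. We let $\prty(\gamma)$ be
the partial assignment to variables $y_1,\dots,y_m$ that is defined on
$y_i$ exactly when $\gamma$ completes $V_i$, and then has the value
$\bigoplus_{x\in V_i}\gamma(x)$. Note that $\gamma\subseteq\gamma'$
implies $\prty(\gamma)\subseteq\prty(\gamma')$.

For a $k$-CNF formula $F$ over $y_1,\dots,y_m$ and $b\ge1$, the
\emph{XOR substitution} $F[\oplus_b]$ is a $kb$-CNF formula over $m$
blocks of $b$ variables each. Its axioms are the clauses $C_\gamma$
such that $\prty(\gamma)=\alpha_A$ for an axiom $A$ of $F$ and
$\gamma$ sets no variables outside the blocks it completes. If $F$ is
unsatisfiable, then so is $F[\oplus_b]$. We apply this substitution to
the following formulas.

\begin{theorem}[\cite{BI13,BT16}]\label{th:width}
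  For every $\varepsilon>0$ there is a $k$ such that, for infinitely
  many~$m$, some unsatisfiable $k$-CNF formula over $m$ variables has
  no resolution refutation of width less than $(1-\varepsilon)m$.
\end{theorem}

A \emph{decision list} of length $S$ is a sequence
$(\alpha_1,c_1),\dots,(\alpha_S,c_S)$ of partial assignments and bits
such that every total assignment extends some~$\alpha_j$. Its output
on a total assignment is $c_j$ for the least such~$j$.

A set $N\subseteq\{0,1\}^\Delta$ \emph{shatters} $H\subseteq\Delta$ if
every assignment to $H$ extends to a member of~$N$. We need Pajor's
form of the Sauer--Shelah lemma, and recall its short proof.

\begin{lemma}[\cite{Paj85}]\label{lem:pajor}
  Every $N\subseteq\{0,1\}^\Delta$ shatters at least $|N|$ subsets
  of~$\Delta$.
\end{lemma}

\begin{proof}
  Use induction on $|\Delta|$, the case $\Delta=\emptyset$ being
  clear. Pick $x\in\Delta$ and split $N$ by the value of $x$ into
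  $N_0,N_1\subseteq\{0,1\}^{\Delta\setminus\{x\}}$. If one of $N_0$
  and $N_1$ shatters $H$, then so does $N$. If both do, then $N$ also
  shatters $H\cup\{x\}$. Hence $N$ shatters at least $|N_0|+|N_1|$
  sets.
\end{proof}

\section{The first live clause}\label{sec:warmup}

Throughout this section, $F$ is an unsatisfiable $k$-CNF formula over
$y_1,\dots,y_m$ that has no refutation of width at most $w$, where
$w\ge k$. Let $\Fam$ be the family of partial assignments to
$y_1,\dots,y_m$ that falsify no clause derivable from $F$ in width at
most~$w$.

\begin{lemma}[\cite{AD08}]\label{lem:family}
  The family $\Fam$ contains the empty assignment and is closed under
  taking subassignments. No member falsifies an axiom of~$F$. If
  $\beta\in\Fam$, $|\beta|\le w$, and $y\notin\dom(\beta)$, then one
  of the two extensions of $\beta$ to $y$ is in~$\Fam$.
\end{lemma}

\begin{proof}
  Only the last claim needs an argument. If it fails, there are
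  clauses $A\lor y$ and $B\lor\overline{y}$, both derivable in width
  at most $w$, such that $\beta$ falsifies $A\lor B$. This resolvent
  has width at most $|\beta|\le w$, which contradicts $\beta\in\Fam$.
\end{proof}

Let $\rho$ be a restriction of the variables of $F[\oplus_b]$. We say
that a clause $C$ is \emph{live} under $\rho$ if $\alpha_C$ is
consistent with $\rho$ and $\prty(\alpha_C\cup\rho)\in\Fam$.

\begin{lemma}\label{lem:first}
  Let $\pi$ be a refutation of $F[\oplus_b]$ and let $\rho$ be a
  restriction that completes no block. Then some clause of $\pi$ is
  live under $\rho$. If $C$ is the first such clause, then
  $\alpha_C\cup\rho$ completes more than $w$ blocks.
\end{lemma}

\begin{proof}
  The empty clause is live, since $\prty(\rho)$ is empty. Let $C$ be
  the first live clause and put $\gamma=\alpha_C\cup\rho$. No axiom is
  live, because no member of $\Fam$ falsifies an axiom of $F$.
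  Subclauses of live clauses are live, so $C$ is not obtained by
  weakening. Hence $C$ is the resolvent of two earlier clauses over
  some variable~$x$.

  Suppose that $\gamma$ completes at most $w$ blocks. We claim that
  some $\gamma'\supseteq\gamma$ sets $x$ and has
  $\prty(\gamma')\in\Fam$. If $\gamma$ sets $x$, take
  $\gamma'=\gamma$. If setting $x$ does not complete its block, give
  $x$ either value. Otherwise the two values of $x$ give the two
  parities of its block, and Lemma~\ref{lem:family} says that one of
  them keeps us in~$\Fam$.

  Now $\gamma'$ falsifies one of the two premises, say $C'$. Then
  $\alpha_{C'}\cup\rho\subseteq\gamma'$, so $C'$ is live. This
  contradicts the choice of~$C$.
\end{proof}

If we forget that $C$ comes first, we obtain a bottleneck argument and
recover the base of Beck and Impagliazzo.

\begin{proposition}\label{prop:warmup}
  $S^*(F[\oplus_b])\ge(3/2)^{bw}/6^m$.
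\end{proposition}

\begin{proof}
  Let $\Bot_\rho$ be the set of clauses $C$ such that $\alpha_C$ is
  consistent with $\rho$ and $\alpha_C\cup\rho$ completes more than
  $w$ blocks. By Lemma~\ref{lem:first}, this is a bottleneck whenever
  $\rho$ completes no block.

  Let $\rho$ independently set each variable to $0$, set it to $1$, or
  leave it unset, each with probability $1/3$. Fix $C$. For a variable
  of $C$, the probability that $\rho$ does not contradict $\alpha_C$
  is $2/3$. For any other variable, the probability that $\rho$ sets
  it is $2/3$. A union bound over the possible sets of completed
  blocks gives $\Pr[C\in\Bot_\rho]\le2^m(2/3)^{bw}$. The event that
  $\rho$ completes no block has probability at least $3^{-m}$.
  Conditioning on it gives a random bottleneck that contains each
  clause with probability at most $6^m(2/3)^{bw}$.
\end{proof}

For the formulas of Theorem~\ref{th:width} with small $\varepsilon$,
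and for a large constant $b$, this bound exceeds $c^{bm}$ for any
given $c<3/2$. This proves the second statement of
Theorem~\ref{th:barrier}.

\section{A lower bound beyond three halves}\label{sec:main}

The goal of this section is the following relation between width and
size.

\begin{theorem}\label{th:lifting}
  Let $F$ be an unsatisfiable $k$-CNF formula over $m$ variables that
  has no resolution refutation of width at most $w$, where $w\ge k$.
  Then for every $b\ge1$, every resolution refutation of $F[\oplus_b]$
  has size at least
  \[
    \frac{(112/73)^{bw}}{\bigl(288(b+1)\bigr)^{m}} .
  \]
\end{theorem}

From now on a random restriction is drawn from the product
distribution $\mu$ that leaves each variable unset with probability
$1/4$ and sets it to each of $0$ and $1$ with probability~$3/8$.

\subsection{A counting lemma for ordered partial assignments}

We first isolate a statement that does not mention proofs. Let $V$ be
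a set of variables partitioned into $t$ blocks $V_1,\dots,V_t$ of size
$b$ each, and let $\beta$ prescribe a parity $\beta_i$ for each block.
Let $\alpha_1,\dots,\alpha_S$ be any sequence of partial assignments
to~$V$.

We say that $\alpha_j$ \emph{fits} a restriction $\rho$ of $V$ if the
two are consistent and every block $V_i$ completed by
$\alpha_j\cup\rho$ has parity~$\beta_i$. Let $j(\rho)$ be the least
$j$ such that $\alpha_j$ fits $\rho$, if there is one. We call $\rho$
\emph{tight} if $j(\rho)$ exists and $\alpha_{j(\rho)}\cup\rho$ sets
all variables in~$V$. Let $\Tight$ be the set of tight restrictions.

\begin{lemma}\label{lem:counting}
  $\mu(\Tight)^2\le S\,(2b+2)^t\,(73/112)^{bt}$.
\end{lemma}

To prepare for the proof, we cut tight restrictions into two parts.
For an index $j$ and a restriction $\tau$ consistent with $\alpha_j$,
define
\begin{align*}
  \Delta(j,\tau)&=V\setminus\bigl(\dom(\alpha_j)\cup\dom(\tau)\bigr),\\
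  N(j,\tau)&=\bigl\{u\in\{0,1\}^{\Delta(j,\tau)} :
     \tau\cup u\in\Tight\text{ and }j(\tau\cup u)=j\bigr\}.
\end{align*}
A \emph{splitting} is a triple $(j,\tau,u)$ with $u\in N(j,\tau)$.
Splittings correspond one-to-one to pairs $(\rho,\Delta)$ with
$\rho\in\Tight$ and $\Delta\subseteq V\setminus\dom(\alpha_{j(\rho)})$.
Indeed, a tight $\rho$ sets every variable in such a set $\Delta$, and
we take $j=j(\rho)$, let $u$ be the part of $\rho$ on $\Delta$, and
let $\tau$ be the rest.

For each pair $(j,\tau)$ we use Lemma~\ref{lem:pajor} to fix an
injection
\[
  u\mapsto H(j,\tau,u)
\]
from $N(j,\tau)$ to the subsets of $\Delta(j,\tau)$ shattered by
$N(j,\tau)$. Write $\Delta=\Delta(j,\tau)$ and $H=H(j,\tau,u)$. The
\emph{key} of the splitting $(j,\tau,u)$ consists of
\begin{itemize}
\item the restriction $\tau$;
\item the set $U=\Delta\setminus H$;
\item for each block $V_i$, the number $|\Delta\cap V_i|$ and the
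  parity of $u$ on $\Delta\cap V_i$.
\end{itemize}
The key lists neither $j$ nor $H$. The next lemma, which is the heart
of the argument, says that it determines them nevertheless.

\begin{lemma}\label{lem:keys}
  Distinct splittings have distinct keys.
\end{lemma}

\begin{proof}
  Suppose that $(j,\tau,u)$ and $(j',\tau,u')$ have the same key and
  that $j\le j'$. Write $\Delta,H$ and $\Delta',H'$ for their sets, so
  that $\Delta\setminus H=U=\Delta'\setminus H'$. If $j=j'$, then
  $\Delta=\Delta'$. Hence $H=H'$, and $u=u'$ by injectivity.

  Assume now that $j<j'$. Since $N(j',\tau)$ shatters $H'$, some
  $v\in N(j',\tau)$ agrees with $\alpha_j$ on
  $H'\cap\dom(\alpha_j)$. We show that $\alpha_j$ fits $\tau\cup v$,
  which contradicts $j(\tau\cup v)=j'$.

  For consistency, note that the domain of $\tau\cup v$ is the union
  of $\dom(\tau)$, $U$, and~$H'$. The assignment $\alpha_j$ is
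  consistent with $\tau$. It sets no variable in $U$, because
  $U\subseteq\Delta$. On $H'$ it is consistent with $v$ by the choice
  of~$v$.

  Next, let $V_i$ be a block completed by $\alpha_j\cup\tau\cup v$.
  The variables in $\Delta\cap V_i$ are set by neither $\alpha_j$ nor
  $\tau$, so they are set by $v$. Thus
  $\Delta\cap V_i\subseteq\Delta'\cap V_i$. The keys say that these
  two sets have the same size, so they are equal. Both
  $\alpha_{j'}\cup\tau\cup v$ and $\alpha_{j'}\cup\tau\cup u'$ are
  total assignments with parity $\beta_i$ on $V_i$. Therefore $v$ and
  $u'$ have the same parity on $\Delta'\cap V_i$, and by the keys this
  is also the parity of $u$ on $\Delta\cap V_i$. On
  $V_i\setminus\Delta$, both $\alpha_j\cup\tau\cup v$ and
  $\alpha_j\cup\tau\cup u$ are given by $\alpha_j\cup\tau$. So these
  two assignments have the same parity on $V_i$, and this parity is
  $\beta_i$ because $\alpha_j$ fits $\tau\cup u$.
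\end{proof}

\subsection{Proof of the counting lemma}

In a splitting $z=(j,\tau,u)$, every variable has exactly one of the
five roles in the following table. We define two weights $P(z)$ and
$K(z)$ as products over all variables of the entries for their roles.
\[
  \renewcommand{\arraystretch}{1.25}
  \begin{array}{l|c|c|c}
    \text{role} & P & K & P^2/K\\ \hline
    \text{set by }\alpha_j\text{ but not by }\tau & 1/4 & 1/4 & 1/4\\
    \text{set by both }\alpha_j\text{ and }\tau & 3/8 & 7/20 & 45/112\\
    \text{set by }\tau\text{ but not by }\alpha_j & 3/10 & 7/20 & 9/35\\
    \text{in }U & 3/40 & 1/20 & 9/80\\
    \text{in }H & 3/40 & 1/4 & 9/400
  \end{array}
\]
We estimate the sums of $P$, $K$, and $P^2/K$ over all splittings.

First, draw $\rho$ from $\mu$. If it is tight, form $\Delta$ by
including each variable outside $\dom(\alpha_{j(\rho)})$ independently
with probability $1/5$. Since $\frac38\cdot\frac45=\frac3{10}$ and
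$\frac38\cdot\frac15=\frac3{40}$, the probability of obtaining the
splitting $z$ is exactly $P(z)$. Hence
\begin{equation}\label{eq:P}
  \sum_z P(z)=\mu(\Tight).
\end{equation}

Second, $K(z)$ depends only on $\tau$ and $U$. It has a factor $7/20$
for each variable set by $\tau$, a factor $1/20$ for each variable in
$U$, and a factor $1/4$ for every other variable. Summing this product
over all pairs $(\tau,U)$ with $U$ disjoint from $\dom(\tau)$ gives
$\bigl(2\cdot\frac7{20}+\frac1{20}+\frac14\bigr)^{bt}=1$. The rest of
a key takes at most $(2b+2)^t$ values. So Lemma~\ref{lem:keys} yields
\begin{equation}\label{eq:K}
  \sum_z K(z)\le(2b+2)^t .
\end{equation}

Third, fix $j$. A splitting with this index is determined by the roles
of the variables and by the values of those that are set by $\tau$ but
not by~$\alpha_j$. Indeed, the other values of $\tau$ agree with
$\alpha_j$, and once $\tau$ is known, the set $H$ determines~$u$. A
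variable in $\dom(\alpha_j)$ has one of the first two roles, and any
other variable has one of the last three. We have
\[
  \frac14+\frac{45}{112}=\frac{73}{112}
  \qquad\text{and}\qquad
  2\cdot\frac9{35}+\frac9{80}+\frac9{400}=\frac{909}{1400}<\frac{73}{112}.
\]
So the splittings with index $j$ contribute at most $(73/112)^{bt}$ to
the sum of $P^2/K$, and
\begin{equation}\label{eq:ratio}
  \sum_z\frac{P(z)^2}{K(z)}\le S\,(73/112)^{bt}.
\end{equation}

By the Cauchy--Schwarz inequality,
$\bigl(\sum_zP(z)\bigr)^2\le\sum_zK(z)\cdot\sum_zP(z)^2/K(z)$.
Substituting \eqref{eq:P}, \eqref{eq:K}, and \eqref{eq:ratio} proves
Lemma~\ref{lem:counting}. \qed

\subsection{Size bounds for decision lists and resolution}

We begin with the simpler application.

\begin{proof}[Proof of Theorem~\ref{th:dl}]
  Let $(\alpha_1,c_1),\dots,(\alpha_S,c_S)$ compute parity. Given any
  restriction $\rho$, let $j$ be the least index such that $\alpha_j$
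  is consistent with $\rho$. The list outputs $c_j$ on every total
  extension of $\alpha_j\cup\rho$. Parity changes when one bit is
  flipped, so $\alpha_j\cup\rho$ is total and has parity~$c_j$.

  Choose a bit $\beta$ such that $c_j=\beta$ with probability at least
  $1/2$ under $\mu$. View the $n$ variables as one block with
  prescribed parity $\beta$. Every $\rho$ with $c_j=\beta$ is then
  tight, and Lemma~\ref{lem:counting} gives
  $1/4\le S(2n+2)(73/112)^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lifting}]
  Let $\pi$ be a refutation of $F[\oplus_b]$, and define $\Fam$ and
  liveness as in Section~\ref{sec:warmup}. Say that a restriction
  $\eta$ \emph{yields} $\beta$ if $\eta$ completes no block and the
  first clause $C$ of $\pi$ that is live under $\eta$ satisfies
  $\prty(\alpha_C\cup\eta)=\beta$.

  With probability at least $4^{-m}$, a restriction drawn from $\mu$
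  completes no block. By Lemma~\ref{lem:first} it then yields some
  $\beta\in\Fam$ with $|\beta|>w$. There are at most $3^m$ candidates
  for $\beta$, so we can fix one that is yielded with probability at
  least $12^{-m}$. Put $t=|\beta|$, and let $V$ be the union of the
  $t$ blocks on which $\beta$ is defined. Since $\mu$ is a product
  distribution, we can also fix a restriction $\sigma$ of the
  variables outside $V$ such that
  \begin{equation}\label{eq:yield}
    \Pr_\rho\,[\,\sigma\cup\rho\text{ yields }\beta\,]\ge12^{-m},
  \end{equation}
  where $\rho$ is a restriction of $V$ drawn from~$\mu$.

  Call a clause $C$ of $\pi$ \emph{admissible} if $\alpha_C$ is
  consistent with $\sigma$ and $\alpha_C\cup\sigma$ completes no block
  outside~$V$. List the admissible clauses $C_1,\dots,C_S$ in the
  order in which they occur in $\pi$, and let $\alpha_j$ be the part
  of $\alpha_{C_j}$ on~$V$. We apply Lemma~\ref{lem:counting} to this
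  sequence, with the parities prescribed by~$\beta$.

  If $\alpha_j$ fits $\rho$, then $\alpha_{C_j}$ is consistent with
  $\sigma\cup\rho$ and
  $\prty(\alpha_{C_j}\cup\sigma\cup\rho)\subseteq\beta$. Since $\Fam$
  is closed under subassignments, $C_j$ is then live under
  $\sigma\cup\rho$.

  Now suppose that $\sigma\cup\rho$ yields $\beta$. Its first live
  clause is admissible, so it is some $C_j$. Moreover, $\alpha_j$ fits
  $\rho$, and $\alpha_j\cup\rho$ sets all of $V$. By the previous
  paragraph no earlier member of the sequence fits $\rho$. Hence
  $\rho$ is tight. From \eqref{eq:yield} and Lemma~\ref{lem:counting}
  we get
  \[
    144^{-m}\le S\,(2b+2)^t\,(73/112)^{bt}.
  \]
  The theorem follows because $w<t\le m$ and $S$ is at most the size
  of~$\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
  We may assume that $c>1$. Choose $\varepsilon>0$ so small, and then
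  $b$ so large, that
  \[
    \frac{(112/73)^{1-2\varepsilon}}{\bigl(288(b+1)\bigr)^{1/b}}\ge c .
  \]
  Let $F$ be a $k_0$-CNF formula over $m$ variables given by
  Theorem~\ref{th:width} for this $\varepsilon$, and put
  $w=\lceil(1-2\varepsilon)m\rceil$. For large $m$ we have
  $k_0\le w<(1-\varepsilon)m$. Then $F[\oplus_b]$ is an unsatisfiable
  $k_0b$-CNF formula over $n=bm$ variables, and by
  Theorem~\ref{th:lifting} it requires size at least~$c^n$.
\end{proof}

\section{The limit of bottleneck counting}\label{sec:barrier}

We now prove the first statement of Theorem~\ref{th:barrier}. Let $F$
be an unsatisfiable $k$-CNF formula over $x_1,\dots,x_n$. We give the
clauses nonnegative weights of small total such that every bottleneck
has weight at least~$1$.

A \emph{node} is a string $s\in\{0,1,*\}^i$ of length $|s|=i\le n$. We
read it as a partial assignment to $x_1,\dots,x_i$ in which $*$ means
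unset, and write $C_s$ for the corresponding clause. A node of length
less than $n$ has the three children $s0$, $s1$, and $s*$. A clause is
\emph{attached} to $s$ if it is obtained from $C_s$ by adding at most
$k$ literals. In particular $C_s$ is attached to $s$, and all axioms
are attached to the root. Define
\[
  \omega(C)=\sum_{s\,:\,C\text{ is attached to }s}2^{-|s|}.
\]
At most $(2n+1)^k$ clauses are attached to each node, so
\begin{equation}\label{eq:total}
  \sum_C\omega(C)\le(2n+1)^k\sum_{i=0}^n(3/2)^i\le3\,(2n+1)^k(3/2)^n .
\end{equation}

\begin{lemma}\label{lem:weight}
  Every bottleneck $\Bot$ for $F$ satisfies
  $\sum_{C\in\Bot}\omega(C)\ge1$.
\end{lemma}

\begin{proof}
  Call a node \emph{blocked} if a clause of $\Bot$ is attached to it.
  Working up from the leaves, call a node \emph{bad} if it is blocked
  or has at least two bad children. By induction, if $s$ is bad, then
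  the sum of $2^{-|s'|}$ over the blocked nodes $s'$ in the subtree
  of $s$ is at least $2^{-|s|}$. So the lemma holds if the root is
  bad.

  Suppose that the root is not bad. Starting from the root and always
  selecting two children that are not bad, we obtain a complete binary
  tree $T$ of depth $n$ with no blocked node. We construct a
  refutation of $F$ in which every clause is attached to a node
  of~$T$. This refutation avoids $\Bot$, which is a contradiction.

  Let $s$ be a node of $T$ and let $j$ be a position with $s_j=*$. The
  sibling in $T$ of the prefix $s_1\cdots s_j$ has the form
  $s_1\cdots s_{j-1}c_j$ for some bit $c_j$. We call the clause of
  this sibling a \emph{hypothesis} of~$s$. We show, by induction from
  the leaves, that $C_s$ can be derived from $F$ and the hypotheses of
  $s$ using only clauses attached to nodes of~$T$.

  Let $s$ be a leaf. Extend it to a total assignment by setting
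  $x_j=1-c_j$ whenever $s_j=*$. This assignment falsifies an axiom
  $A$, which we weaken to $C_s\lor A$. Each literal $\ell$ of $A$ that
  is not in $C_s$ is over a variable $x_j$ with $s_j=*$, and is false
  when $x_j=1-c_j$. The hypothesis for position $j$ consists of
  $\overline{\ell}$ and a subclause of $C_s$, so resolving with it
  removes $\ell$ and adds nothing. After at most $k$ such steps we
  reach $C_s$. All clauses from $C_s\lor A$ onwards are attached
  to~$s$.

  Let $s$ be an inner node. If its children in $T$ are $s0$ and $s1$,
  then they have the same hypotheses as $s$. We derive $C_{s0}$ and
  $C_{s1}$ and resolve them. Otherwise the children are $sc$ and $s*$
  for some bit~$c$. We first derive $C_{sc}$, which needs only the
  hypotheses of $s$. The only additional hypothesis of $s*$ is
  $C_{sc}$, so we can then derive $C_{s*}$, which is the same clause
  as~$C_s$.

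  The root has no hypotheses, and its clause is empty. This completes
  the construction.
\end{proof}

Now let $\Bot$ be a random bottleneck that contains each clause with
probability at most~$\lambda$. Taking expectations in
Lemma~\ref{lem:weight} gives $1\le\lambda\sum_C\omega(C)$. Together
with \eqref{eq:total}, this finishes the proof of
Theorem~\ref{th:barrier}.

Note that the weights $\omega$ do not depend on $F$. Note also that
Lemma~\ref{lem:weight} limits arguments that choose the bottleneck
after seeing the refutation, as long as the choice is made by
averaging and works equally well for weighted sets of clauses. Such an
argument would find a bottleneck of $\omega$-weight less than~$1$.

\section{An upper bound for XOR-substituted formulas}\label{sec:upper}

To show how far our formulas can be pushed, we record a simple upper
bound. It adapts the construction of threshold circuits for parity
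with about $5^{n/3}$ conjunctions in~\cite{BBGL08}.

\begin{proposition}\label{prop:upper}
  Let $F$ be an unsatisfiable $k$-CNF formula over $m$ variables, let
  $b$ be a multiple of~$3$, and put $n=bm$. Then $F[\oplus_b]$ has a
  resolution refutation of size at most $3\cdot2^{kb}\cdot5^{n/3}$.
\end{proposition}

\begin{proof}
  Split every block into triples. A \emph{state} is a partial
  assignment that leaves each triple entirely unset or gives it one of
  the four values of even parity. There are $5^{n/3}$ states. We
  derive $C_\alpha$ for all states $\alpha$, in decreasing order of
  $|\alpha|$, ending with the empty clause.

  Given $\alpha$, pretend that all unset triples have odd parity. The
  resulting block parities falsify an axiom $A$ of $F$. Let $u$ range
  over the at most $2^{kb}$ assignments to the unset triples in the
  blocks of~$A$. If $u$ makes all of them odd, then $\alpha\cup u$
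  falsifies an axiom of $F[\oplus_b]$. Otherwise $\alpha\cup u$
  extends a state larger than $\alpha$. In both cases
  $C_{\alpha\cup u}$ is a weakening of an available clause. Resolving
  over the variables of $u$ gives $C_\alpha$, using at most
  $3\cdot2^{kb}$ clauses in all.
\end{proof}

Since $5^{1/3}<1.71$, the best base that XOR substitution with large
blocks can give in general resolution lies between $1.534$ and $1.71$.
For the same formulas the base tends to $3/2$ for fractional size, by
Proposition~\ref{prop:warmup} and Theorem~\ref{th:barrier}, and to $2$
for regular resolution~\cite{BT17}.

\section{Concluding remarks}\label{sec:conclusion}

We have shown that bottleneck counting stops exactly at the base $3/2$
for $k$-CNF formulas, and that the size of general resolution
refutations does not. The additional information that we use is the
order in which the clauses are derived.

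The main open problem is still whether SETH holds for general
resolution. By Theorem~\ref{th:barrier}, a proof cannot be a union
bound over a random bottleneck, and by Proposition~\ref{prop:upper} it
cannot use XOR substitution. Replacing parity by a random function of
$b$ bits defeats the construction in Section~\ref{sec:upper} on a
single block, since a counting argument shows that such a function
needs decision lists of length $\Omega(2^b/b)$. A natural first step
would be a direct product theorem, saying that a decision list that
outputs the values of $m$ disjoint copies of this function needs
length $2^{(1-\varepsilon)bm}$.

A more modest problem is to find the right base for parity, in
decision lists or in resolution. We have not optimized the weights in
Lemma~\ref{lem:counting}, but we expect that a substantial improvement
needs more than a better choice of weights. Our proof uses only $|N|$
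of the sets shattered by $N$, and there are often many more.

Finally, it would be interesting to know whether Theorem~\ref{th:main}
extends to polynomial calculus resolution and to Sherali--Adams with
variables for negated literals, as the lower bounds in~\cite{ALN16}
do. Our argument needs a first live clause, and in a static proof
system there is no evident order to use.

\end{document}
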